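# The Hirzebruch property for pseudolines, and Langer's inequality for smooth arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Panov proved that exactly four arrangements of straight lines in $\mathbb{RP}^2$ have the Hirzebruch property, and de Borbon recently gave a second proof. We remove the hypothesis that the lines are straight. More strongly, every arrangement of $n$ pseudolines has a member with more than $n/3+1$ vertices, unless it is one of the four reflection arrangements. The proof uses $SO(3)$ instantons. It also shows that Langer's inequality holds for arrangements of smoothly embedded spheres in $\mathbb{CP}^2$.

## 1. Introduction

A *pseudoline arrangement* is a finite set of non-contractible simple closed curves in $\mathbb{RP}^2$, any two of which meet in exactly one point, where they cross. Two arrangements are *isomorphic* if a homeomorphism of $\mathbb{RP}^2$ carries one to the other. Pseudoline arrangements represent the simple oriented matroids of rank three. Most of them are not isomorphic to arrangements of straight lines [BLSWZ].

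A *smooth arrangement* is a finite set of smoothly embedded oriented 2-spheres in $\mathbb{CP}^2$, each homologous to a line, any two of which meet in exactly one point. Near each intersection point we require an oriented chart in which the spheres are complex lines in $\mathbb C^2$.

In both settings we call the members $L_1,\dots,L_n$ *lines*, and **we always assume that they do not all pass through one point**. The intersection points are the *vertices*. We write $m_v$ for the number of lines through $v$, $t_m$ for the number of vertices with $m_v=m$, and $r_i$ for the number of vertices on $L_i$. Note that
$$m_v\le r_i\quad\text{whenever }v\notin L_i. \tag{1.1}$$
The arrangement has the *Hirzebruch property* if $n=3k$ and $r_i=k+1$ for all $i$.

### Previous results

Hirzebruch [Hi] asked whether all complex line arrangements with this property come from reflection groups. Panov [Pa] proved that the real ones are the reflection arrangements of $(A_1)^3$, $A_3$, $B_3$ and $H_3$, using polyhedral Kähler metrics. De Borbon [dB] reproved this by moving the arrangement to a point-balanced position. Both proofs need straight lines.

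For complex line arrangements with all $m_v\le 2n/3$, Langer [La] proved that $\sum_v m_v\ge n(n+3)/3$. Han [Han] showed that every real line arrangement has a line with at least $n/3+1$ vertices. For pseudolines, a linear bound with a much smaller constant is known [Du], and there are examples with at most $4n/9$ vertices on every line [LPS]. De Borbon and Panov [dBP, Conjecture 7.42] conjectured that a weighted form of Langer's inequality holds for pseudolines, and that equality at stable weights forces stretchability.

For smooth arrangements, obstructions have been obtained from branched covers, the 10/8 theorem and Donaldson's diagonalisation theorem [RS, AG, AMP]. Aceto and Golla [AG] ask whether there must always be a double or triple point.

### New results

**Theorem A.** *For an arrangement of $n$ pseudolines, the following are equivalent.*

1. *Every line contains at most $n/3+1$ vertices.*
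2. *The arrangement has the Hirzebruch property.*
3. *The arrangement is isomorphic to the reflection arrangement of $(A_1)^3$, $A_3$, $B_3$ or $H_3$.*

**Theorem B.** *Give the lines of a smooth arrangement, or of a pseudoline arrangement, weights $a_i\ge0$ with sum $s>0$. Suppose that $\sum_{L_i\ni v}a_i\le 2s/3$ for every vertex $v$. Then*
$$\sum_i (r_i-1)a_i^2\ge \frac{s^2}{3}.$$
*In particular, if all $m_v\le 2n/3$, then $\sum_v m_v\ge n(n+3)/3$. Equivalently,*
$$t_2+\tfrac34t_3\ \ge\ n+\sum_{m\ge5}\Big(\frac{m^2}{4}-m\Big)t_m. \tag{1.2}$$
*Equality holds in (1.2) if and only if the arrangement has the Hirzebruch property.*

**Corollary C.** *Every smooth arrangement has a line with at least $n/3+1$ vertices, and has a double or triple point.*

Theorems A and B prove both parts of the de Borbon–Panov conjecture for equal weights. Corollary C answers the question of Aceto and Golla for smooth arrangements. We do not settle Hirzebruch's question over $\mathbb C$, or the full conjecture of [dBP] for unequal weights.

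### Method

Blowing up the vertices turns the lines into disjoint spheres. A Donaldson invariant provides an instanton of energy $3$. When a neighbourhood of the $i$-th sphere is pulled away from the rest of the manifold, it takes energy at least $1/(r_i-1)$ with it. This gives Theorem B.

For a Hirzebruch arrangement no energy is left over, so the complement carries a flat connection. For pseudolines, its holonomy gives a spherical polygon at each vertex, and an area count shows that $k\le5$.

The use of small instanton energies at lens space singularities goes back to Fintushel and Stern [FS]. The flat connection replaces Panov's metric. The use of spherical polygons, and of angle sums in the star of a vertex, follows ideas in [Pa].

## 2. Instantons on the blown-up plane

Fix a smooth arrangement and blow up all its vertices. The result $X$ is a connected sum of $\mathbb{CP}^2$ with copies of $\overline{\mathbb{CP}}{}^2$. Write $H$ for the line class and $E_v$ for the exceptional spheres. The proper transforms $S_i$ of the lines are disjoint spheres, with
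$$[S_i]=H-\sum_{v\in L_i}E_v,\qquad S_i^2=-b_i,\qquad b_i:=r_i-1\ge1.$$

Let $Q\to X$ be the $SO(3)$-bundle with $w_2=H \bmod 2$ and $p_1=-3$. Normalise the Yang–Mills energy $e(A)$ so that $e(A)=-p_1$ for anti-self-dual (ASD) connections on closed manifolds.

We use Uhlenbeck's compactness and removable singularity theorems, and the generic metrics theorem, as in [DK, Chapter 4]. A non-flat instanton on $S^4$ has energy at least $4$. Thus **no bubbling occurs in a sequence of ASD connections of energy $3$**.

### 2.1. Existence

The *period point* of a metric on $X$ is the class $\omega$ of its self-dual harmonic 2-form, normalised by $\omega^2=1$ and $\omega\cdot H>0$. Put
$$\mathcal W=\{\zeta\in H^2(X;\mathbb Z):\ \zeta\equiv H \bmod 2,\ \zeta^2=-3,\ \zeta\cdot H>0\},$$
$$\mathcal C=\{\omega\in H^2(X;\mathbb R):\ \omega^2>0,\ \omega\cdot H>0,\ \omega\cdot\zeta>0\text{ for all }\zeta\in\mathcal W\}.$$
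The hyperplanes $\zeta^\perp$ are the walls for $Q$. They are locally finite in the positive cone, and $\mathcal C$ is the open chamber containing $H$.

**Proposition 2.1.** *For every generic metric with period point in $\mathcal C$, the bundle $Q$ has an ASD connection.*

*Proof.* The moduli space has dimension $-2p_1-3(1+b^+)=0$. Its signed count is a Donaldson invariant, which depends only on the chamber of the period point ([Ko, KM]; see also [Gö, §2]). We recall the known computation showing that it is $\pm1$ in $\mathcal C$.

Identify $X$ with a complex blow-up of $\mathbb{CP}^2$, and take the polarisation $H-\delta\sum E_v$ with $\delta>0$ small and rational. The pull-back $\mathcal T$ of the stable bundle $T_{\mathbb{CP}^2}(-1)$ is stable for this polarisation. It has $c_1=H$ and $c_2=1$.

Let $\mathcal T'$ be any stable rank two bundle with these Chern classes. Riemann–Roch gives $\chi(\mathcal T,\mathcal T')=4-(4c_2-c_1^2)=1$. Since $K_X$ has negative degree, stability gives
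$$\operatorname{Ext}^2(\mathcal T,\mathcal T')=\operatorname{Hom}(\mathcal T',\mathcal T\otimes K_X)^*=0.$$
So there is a nonzero map $\mathcal T\to\mathcal T'$, which must be an isomorphism. It also follows that $\operatorname{Ext}^1(\mathcal T,\mathcal T)=0$. By Donaldson's correspondence between stable bundles and ASD connections [DK, Chapter 6], the moduli space is one regular point. ∎

### 2.2. The chamber

For a set $I$ of indices put
$$\sigma=\sum_{i\in I}\frac1{b_i},\qquad \sigma_v=\sum_{i\in I,\ v\in L_i}\frac1{b_i}.$$
We consider the condition
$$3\le\sigma\le4,\qquad 2\sigma_v<1+\sigma\quad\text{for all }v. \tag{2.1}$$

**Lemma 2.2.** *Assume (2.1). If $\omega^2>0$, $\omega\cdot H>0$ and $\omega\cdot S_i=0$ for all $i\in I$, then $\omega\in\mathcal C$.*

*Proof.* The class
$$\omega_0=H+\sum_{i\in I}S_i/b_i=(1+\sigma)H-\sum_v\sigma_vE_v$$
is orthogonal to $S_i$ for $i\in I$. Hence $\omega_0^2=\omega_0\cdot H=1+\sigma$, and so $\sum\sigma_v^2=\sigma(1+\sigma)$.

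Write $\zeta\in\mathcal W$ as $dH-2\sum c_vE_v$, where $d>0$ is odd and $4\sum c_v^2=d^2+3$. Then
$$\zeta\cdot\omega_0=d(1+\sigma)-2\sum c_v\sigma_v.$$
If $d=1$ or $d=3$, then $\sum|c_v|=d$, so $\zeta\cdot\omega_0>0$ by (2.1). If $d\ge5$, then $d^2>3\sigma$, and Cauchy–Schwarz gives
$$2\sum c_v\sigma_v\le\sqrt{(d^2+3)\sigma(1+\sigma)}<d(1+\sigma).$$
Thus $\zeta\cdot\omega_0>0$ in all cases.

Let $\zeta_0$ be the projection of $\zeta$ to the orthogonal complement of the $S_i$, $i\in I$. Each $\zeta\cdot S_i$ is odd, so
$$\zeta_0^2=-3+\sum_{i\in I}\frac{(\zeta\cdot S_i)^2}{b_i}\ge\sigma-3\ge0.$$
Also $\zeta_0\cdot\omega_0>0$. So $\zeta_0$ is a nonzero vector in the closed forward cone of the Lorentzian intersection form. Therefore $\zeta\cdot\omega=\zeta_0\cdot\omega>0$. ∎

### 2.3. The energy near a sphere

Let $Y_b=\mathbb P(1,1,b)=S^5/S^1$ be the weighted projective plane, with the quotient of the round metric. It has positive curvature by O'Neill's formula, and $b^-(Y_b)=0$. Near $o=[0:0:1]$ it is modelled on $\mathbb C^2/\mathbb Z_b$.

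The complement of $o$ is the total space of the line bundle of degree $b$ over the sphere $S=\{z_3=0\}$. Let $N_b$ be $Y_b\setminus\{o\}$ with the *opposite* orientation. This is a model for a tubular neighbourhood of a sphere of square $-b$.

An $SO(3)$-connection over a disc lifts uniquely to $SU(2)$. Its holonomy around the boundary therefore defines a conjugacy class in $SU(2)$, which we call the *lifted holonomy*.

**Lemma 2.3.** *Let $A$ be a finite energy ASD connection on an $SO(3)$-bundle over $N_b$ with $w_2[S]\ne0$. There is an odd integer $j$, with $1\le j\le b$, such that:*

* *$e(A)\ge j^2/b$;*
* *as round discs exhaust a fibre of $N_b\to S$, the eigenvalues of their lifted holonomy tend to $e^{\pm\pi \mathrm i j/b}$.*

*Proof.* We use the complex orientation of $Y_b$, for which $A$ is self-dual. By removal of singularities in the orbifold chart, $A$ extends to an orbifold bundle over $Y_b$. This bundle has $p_1=e(A)$.

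The bundle is $\mathfrak{su}(\mathcal E)$ for a Hermitian orbifold bundle $\mathcal E$ of rank two. Indeed, its pull-back to $S^5$ lifts to $SU(2)$. The double cover of $S^1$ acts on the lift, and after tensoring with a suitable character this action descends to $S^1$.

Topologically $\det\mathcal E=\mathcal O(c)$, and $c$ is odd because $w_2[S]\neq0$. Let $p,q \bmod b$ be the isotropy weights of $\mathcal E$ at $o$, so that $p+q\equiv c \bmod b$. Choose representatives with $p+q=c$ and $|p-q|\le b$. Then $j=|p-q|$ is odd.

After tensoring with a line bundle, we may assume that $-b-1\le p,q\le-1$. The bundle $\mathcal E_0=\mathcal O(p)\oplus\mathcal O(q)$ has the same determinant and the same isotropy representation as $\mathcal E$.

Let $D$ be the Dirac operator of the canonical spin$^c$ structure. All cohomology of $\mathcal O(l)$ vanishes for $-b-2<l<0$ [Dol], so $\operatorname{ind}D_{\mathcal E_0}=0$. In Kawasaki's index formula [Ka], the contribution of $o$ depends on the twisting bundle only through its isotropy representation. Using $p_1(\mathfrak{su}(\mathcal E))=c_1^2-4c_2$ and $\int c_1(\mathcal O(1))^2=1/b$, we obtain
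$$\operatorname{ind}D_{\mathcal E}=\int_{Y_b}\big(c_2(\mathcal E_0)-c_2(\mathcal E)\big)=\frac14\Big(e(A)-\frac{j^2}b\Big).$$

Give $\mathcal E$ a connection inducing $A$. Choose its central part so that the trace of the total twisting curvature $F_{\mathcal E}+\frac12F_{K^{-1}}$ is harmonic. Since $b^-(Y_b)=0$, the total twisting curvature is then self-dual, so it acts trivially on negative spinors. The Weitzenböck formula on negative spinors becomes
$$D_{\mathcal E}D_{\mathcal E}^*=\nabla^*\nabla+\mathrm{scal}/4.$$
Hence the cokernel vanishes and the index is nonnegative. This proves the first assertion.

The closure of a fibre is a copy of $\mathbb P(1,b)$, on which $\mathcal O(1)$ has degree $1/b$. On it, $\mathcal E$ and $\mathcal E_0$ are topologically isomorphic, since they have the same degree and isotropy. The boundaries of the discs shrink to $o$, so the limit of the lifted holonomy is the same for all orbifold connections. For a split connection on $\mathcal E_0$, its eigenvalues are $e^{\pm\pi \mathrm i(p-q)/b}$. ∎

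### 2.4. Stretching the necks

**Proposition 2.4.** *If $I$ satisfies (2.1), then $\sigma=3$.*

*Proof.* Identify disjoint tubular neighbourhoods of the $S_i$, $i\in I$, with the $N_{b_i}$, in such a way that the $E_v$ meet them in fibres. Give $X^\circ=X\setminus\bigcup_{i\in I}S_i$ a metric with cylindrical ends $[0,\infty)\times S^3/\mathbb Z_{b_i}$. Rescale the metric of $N_{b_i}$ conformally near $o$ so that its end is asymptotic to the same cylinder.

Truncating the ends and gluing with a cut-off gives metrics $g_T$ on $X$, with necks of length $T\to\infty$. Perturb them, by amounts tending to zero, so that they are generic. They converge on compact subsets of the pieces $X^\circ$ and $N_{b_i}$. Recall that anti-self-duality and $L^2$ norms of 2-forms are conformally invariant. We pass to subsequences without further comment.

Let $\omega_T$ be the self-dual harmonic form representing the period point of $g_T$. It has $L^2$ norm $1$, so by elliptic estimates it converges on compact subsets of each piece. On $N_{b_i}$ the limit is closed, self-dual and square integrable. It therefore extends harmonically over $o$, and it vanishes because $b^-(Y_{b_i})=0$. Thus $[\omega_T]\cdot S_i\to0$.

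Lens spaces are rational homology spheres, so $H_2(X;\mathbb R)$ is spanned by the $S_i$, $i\in I$, and cycles in $X^\circ$. Hence $[\omega_T]$ converges to a class $\omega$ with $\omega^2=1$, $\omega\cdot H>0$ and $\omega\cdot S_i=0$ for $i\in I$. By Lemma 2.2, $[\omega_T]\in\mathcal C$ for large $T$.

Proposition 2.1 now gives $g_T$-ASD connections $A_T$ of energy $3$. There is no bubbling, so modulo gauge they converge on compact subsets to ASD connections $A^\circ$ on $X^\circ$ and $A_i$ on $N_{b_i}$. Since $w_2(Q)[S_i]=1$, Lemma 2.3 applies to each $A_i$ and gives odd integers $j_i$ with
$$3\ \ge\ e(A^\circ)+\sum_{i\in I}e(A_i)\ \ge\ e(A^\circ)+\sum_{i\in I}\frac{j_i^2}{b_i}\ \ge\ \sigma. \tag{2.2}$$
So $\sigma=3$. ∎

**Proposition 2.5.** *Suppose that a smooth arrangement has the Hirzebruch property with $k\ge3$. Then $X^\circ=X\setminus\bigcup_iS_i$ carries a flat $SO(3)$-connection with the following property. On each punctured sphere $E_v\cap X^\circ$, it lifts to a flat $SU(2)$-connection whose holonomy around every puncture has eigenvalues $e^{\pm\pi \mathrm i/k}$.*

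*Proof.* Let $I$ consist of all indices. Then $b_i=k$ and $\sigma=3$, and (1.1) gives $\sigma_v\le(k+1)/k<2$. So (2.1) holds, and equality holds throughout (2.2). Hence $A^\circ$ is flat, every $j_i$ equals $1$, and the $A_i$ account for all the energy.

It follows that, outside sufficiently large compact subsets of the $N_{b_i}$, the energy of $A_T$ is arbitrarily small for large $T$. By Uhlenbeck compactness, $A_T$ is then uniformly close to a flat connection on each unit segment of the remaining necks.

Consider the circles in which $E_v$ meets the cross-sections $S^3/\mathbb Z_k$ of such a neck. Each bounds a fibre disc. The eigenvalues of its lifted holonomy are close to $e^{\pm\pi \mathrm i l/k}$ for some integer $0\le l\le k$. By continuity, $l$ is constant along the neck. At the $N_{b_i}$ end, Lemma 2.3 gives $l=j_i=1$.

Finally, $w_2(Q)[E_v]=0$, so $A_T|_{E_v}$ lifts to $SU(2)$. On each fibre disc this is the lift just used. Restricting to $E_v\cap X^\circ$ and passing to the limit gives the required lift of $A^\circ$. ∎

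## 3. Proofs of Theorem B and Corollary C

### 3.1. Complexifying pseudolines

Ruberman and Starkston [RS] showed that pseudoline arrangements can be complexified. We need control of the real locus, so we give an explicit construction.

Represent the arrangement by a wiring diagram with no vertex at infinity [BLSWZ, Chapter 6]. Thus the lines are graphs of functions $h_1,\dots,h_n$, and for $j<l$ the difference $h_l-h_j$ has a single zero, where it changes from negative to positive.

For each $x$, these sign conditions on $(h_1(x),\dots,h_n(x))$ are convex. Using a partition of unity in $x$, we may therefore assume that the $h_j$ are smooth and that:

* $h_j(x)=jx$ for large $|x|$;
* $h_j$ is affine with slope $j$ near each vertex on its graph.

Let $\chi$ be a compactly supported smooth function equal to $1$ near $0$. For $z=x+\mathrm iy$, put
$$G_j(z)=jz+\chi(y)\big(h_j(x)-jx\big).$$
Outside a compact set $G_j(z)=jz$. So the graphs of the $G_j$ close up to smooth spheres in $\mathbb{CP}^2$, in the class of a line, with distinct points at infinity.

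Since $\operatorname{Im}G_j=jy$, two of these spheres meet only at the real crossing of the corresponding pseudolines. Near that point they are complex lines. We have obtained a smooth arrangement with the same incidences, whose intersection with $\mathbb{RP}^2$ is the given pseudoline arrangement.

### 3.2. Proof of Theorem B

By §3.1 it suffices to treat smooth arrangements. Define $\sigma$ and $\sigma_v$ using all the indices.

*Case 1: $\sigma_v\le2$ for all $v$.* Suppose that $\sigma>3$, and choose a minimal set $I$ with $\sum_{i\in I}1/b_i>3$. This sum is at most $4$, so $I$ satisfies (2.1). This contradicts Proposition 2.4. Hence $\sigma\le3$, and Cauchy–Schwarz gives
$$s^2\le\sigma\sum b_ia_i^2\le3\sum b_ia_i^2.$$
Equality requires that $\sigma=3$ and that $a_ib_i$ be independent of $i$.

*Case 2: $\sigma_v>2$ for some $v$.* Put $\tau=\sigma-\sigma_v>0$. Any two lines meet exactly once, so for all real numbers $y_i$,
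$$\Big(\sum_iy_i\Big)^2+\sum_ib_iy_i^2=\sum_w\Big(\sum_{L_i\ni w}y_i\Big)^2\ge\Big(\sum_{L_i\ni v}y_i\Big)^2.$$
Take $y_i=1/(b_i\sigma_v)$ if $v\in L_i$, and $y_i=-1/(b_i(1+\tau))$ otherwise. This gives $1/\sigma_v+1/(1+\tau)\ge1$, that is, $1/\tau\ge\sigma_v-1$.

Put $s_1=\sum_{L_i\ni v}a_i$ and $s_2=s-s_1$, so that $s_1\le2s_2$ and $s_2>0$. Applying Cauchy–Schwarz to each of the two groups of lines,
$$\sum b_ia_i^2\ \ge\ \frac{s_1^2}{\sigma_v}+(\sigma_v-1)s_2^2\ >\ \frac{s_1^2}2+s_2^2\ \ge\ \frac{s^2}3.$$

This proves the weighted inequality. For $a_i=1$ it says that $\sum m_v=\sum r_i\ge n+n^2/3$, with equality exactly when every $b_i$ equals $n/3$. The form (1.2) follows from $\sum m_v(m_v-1)=n(n-1)$. ∎

### 3.3. Consequences

If all $m_v\le2n/3$, Corollary C is immediate from Theorem B. Otherwise take $v$ with $m_v>2n/3$, and a line $L$ not through $v$. The lines through $v$ cut $L$ in $m_v>n/3+1$ vertices. At most $n-m_v-1<m_v$ of these lie on a third line, so one of them is a double point. This proves Corollary C.

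The same argument shows that condition (1) of Theorem A forces all $m_v\le2n/3$. Equality must then hold in (1.2), so (1) implies (2).

The four reflection arrangements have the Hirzebruch property, with $k=1,2,3,5$. So (3) implies (1). It remains to prove that (2) implies (3).

## 4. Counting, and the cases $k\le5$

From now on we fix a pseudoline arrangement with the Hirzebruch property. For $k=1$ it is the coordinate triangle, so assume $k\ge2$.

The arrangement divides $\mathbb{RP}^2$ into polygonal faces. A face $F$ has $p_F\ge3$ sides. Let $f_0,f_1,f_2$ be the numbers of vertices, edges and faces, and put $\xi=\sum_F(p_F-3)\ge0$. Counting incidences and pairs of lines gives
$$f_1=\sum m_v=3k(k+1),\qquad \sum m_v^2=12k^2.$$
From $\xi=2f_1-3f_2$ and $f_0-f_1+f_2=1$ we get
$$f_0=k^2+k+1+\xi/3,\qquad f_2=2k(k+1)-\xi/3.$$
Consequently
$$\sum_{m\ge3}m(m-2)\,t_m=6k(k-1), \tag{4.1}$$
$$\sum_{m\ge3}(m-2)(m-3)\,t_m=3(k-1)(k-2)+2\xi. \tag{4.2}$$

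The next count is in the spirit of [Sh]. Call an edge *double* if both its ends are double points.

**Lemma 4.1.** *No double edge borders two triangles. If $k\ge3$, then*
$$\sum_{m\ge3}(m-3)(m-5)\,t_m\ \ge\ \tfrac32(k-2)(k-5)+\tfrac32\xi. \tag{4.3}$$

*Proof.* Let $C$ and $C'$ be the lines crossing a double edge at its two ends. A triangle on this edge has apex $C\cap C'$. If there were triangles on both sides, $C$ would have only two vertices. This proves the first assertion.

Similarly, suppose that two opposite sides of a quadrilateral are double edges bordering triangles. These triangles have the same apex, so the line through a third side has only three vertices. This is impossible for $k\ge3$.

Give each face a charge equal to its number of double vertices. The total charge is $4t_2$. Let each triangle pass one unit across each of its double edges. Afterwards a triangle has charge at most $1$, a quadrilateral at most $6$, and a $p$-gon at most $2p$. In each case the charge is at most $1+5(p-3)$. Thus $4t_2\le f_2+5\xi$, which gives
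$$3t_2\le\tfrac32k(k+1)+\tfrac72\xi.$$
Subtracting this from the identity
$$\sum_{m\ge2}(m-3)(m-5)t_m=12k^2-8f_1+15f_0=3k^2-9k+15+5\xi$$
gives (4.3). ∎

**Lemma 4.2.** *If $k\ge4$, then $m_v\le k$ for all $v$.*

*Proof.* We use Ungar's theorem [Un]. Let $N$ be even, and suppose that the sequence $1,\dots,N$ is reversed in $t\ge2$ moves, each of which reverses one or more disjoint increasing blocks. The theorem states that $t\ge N$.

By (1.1), $m_v\le k+1$. Suppose that equality holds. Then every vertex of the other $2k-1$ lines lies on a line through $v$. Choose $N=2k-2$ of these other lines. At most $k<N$ of them are concurrent.

The lines through $v$ cut the Möbius band $\mathbb{RP}^2\setminus\{v\}$ into $k+1$ strips. The chosen lines traverse each strip without crossing one another. Going once round the band reverses their order, in at least two and at most $k+1$ moves. Hence $k+1\ge2k-2$, so $k\le3$. ∎

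**Proposition 4.3.** *If $2\le k\le5$, the arrangement is isomorphic to that of $A_3$, $B_3$ or $H_3$.*

*Proof.* For $k=2$ all $m_v\le3$, so (4.2) gives $\xi=0$.

For $k=3,4,5$ the multiplicities are at most $4,4,5$ respectively. Then (4.3) gives $t_4+\frac32\xi\le3,3,0$ respectively. For $k=3$, (4.2) gives $t_4=3+\xi$, so $\xi=0$. For $k=4$ it gives $t_4=9+\xi$, which is impossible. For $k=5$ we have $t_4=\xi=0$.

So all faces are triangles, and the identities above give the following values.

| $k$ | $t_2$ | $t_3$ | $t_4$ | $t_5$ | $f_2$ |
|---|---|---|---|---|---|
| 2 | 3 | 4 | 0 | 0 | 12 |
| 3 | 6 | 4 | 3 | 0 | 24 |
| 5 | 15 | 10 | 0 | 6 | 60 |

By Lemma 4.1 there are no double edges. Since $4t_2=f_2$, every face has exactly one double vertex.

Suppose that an edge joins two triple points $v,w$. Let $d,d'$ be the double vertices of the two adjacent faces. Let $C$ be the line $wd$ and $C'$ the line $vd'$. The second triangle on the edge $vd$ and the second triangle on the edge $wd'$ both have apex $C\cap C'$. So the only vertices on $C$ are $w$, $d$ and $C\cap C'$, and $k=2$.

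For $k=3,5$ each face therefore has at most one triple vertex. It has exactly one, because $6t_3=f_2$. Thus in all three cases every face has vertex multiplicities $(2,3,m)$, where $m=3,4,5$ respectively.

Make each face a spherical triangle with angles $\pi/2,\pi/3,\pi/m$. These triangles glue to a smooth metric of curvature $1$ on $\mathbb{RP}^2$, in which the pseudolines are geodesics and adjacent faces are mirror images. This is the tiling of the corresponding reflection group. ∎

## 5. Spherical polygons

Assume from now on that $k\ge6$, and put $\varepsilon=\pi/k$. By Lemma 4.2, $m_v\varepsilon\le\pi$ for all $v$.

We allow a convex spherical polygon to have angles equal to $\pi$. We also allow it to degenerate to a segment traversed twice, with angle $0$ at both ends. We write $|P|$ for the area of $P$.

**Proposition 5.1.** *For each vertex $v$ there is a convex polygon $P_v\subset S^2$ with $m_v$ sides of length $\varepsilon$, labelled in cyclic order by the lines through $v$, with the following property. For a face $F$ at $v$, let $\alpha(F,v)$ be the interior angle of $P_v$ between the sides labelled by the two lines bounding $F$ at $v$. Then*
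$$\sum_{v\in F}\alpha(F,v)\ge\pi\quad\text{for every triangular face }F. \tag{5.1}$$

*Proof.* Complexify as in §3.1, and take the flat connection of Proposition 2.5. Identify $SU(2)$ with the sphere $S^3$ of unit quaternions. The holonomy around a positive meridian of any $S_i$ is a rotation through $2\varepsilon<\pi$. It has a unique lift of the form $\exp(\varepsilon x)$ with $x$ a unit imaginary quaternion. Call $x$ its *axis*.

Each open face $F$ is a disc in $X^\circ$. Trivialise the flat bundle over it. A side $e$ of $F$ determines a meridian: travel inside $F$ to a point near $e$, circle the corresponding sphere positively, and return. Let $x(F,e)\in S^2$ be its axis. If the sides $e,e'$ meet at $v$, put
$$\alpha_0(F,v)=\pi-\angle\big(x(F,e),x(F,e')\big).$$
The pairwise distances between three points of $S^2$ sum to at most $2\pi$. So $\alpha_0$ satisfies (5.1).

Near $v$ the arrangement is a complexified real pencil of $m=m_v$ lines. The punctures of $E_v$ lie on its real circle and divide it into $m$ arcs. Each of the $2m$ sectors at $v$ abuts one of these arcs in the blow-up, and opposite sectors abut the same arc. The two meridians belonging to a sector can be slid together into $E_v$. There they become loops that run along the arc and encircle its two endpoints.

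Join the arcs to a base point through one hemisphere of $E_v$. The pairs of meridians then become the cyclically consecutive pairs in a standard system of generators with $\gamma_1\cdots\gamma_m=1$. By Proposition 2.5, the axes of these generators satisfy
$$\exp(\varepsilon x_1)\cdots\exp(\varepsilon x_m)=1.$$
The partial products are the vertices of a closed geodesic polygon in $S^3$, with sides of length $\varepsilon$. Its interior angles are $\pi-\angle(x_j,x_{j+1})$, which are the numbers $\alpha_0(F,v)$.

We now apply Reshetnyak's majorisation theorem [Re; AKP, Chapter 9]. For a closed geodesic polygon of length less than $2\pi$ in a CAT(1) space, it gives a convex polygon in $S^2$ with the same side lengths and with angles at least as large. Take this polygon as $P_v$. Then $\alpha\ge\alpha_0$, which proves (5.1). ∎

At a double point all the angles $\alpha(F,v)$ are $0$. At any vertex, each angle of $P_v$ occurs in two sectors, so Girard's formula gives
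$$\sum_{F\ni v}\alpha(F,v)=2(m_v-2)\pi+2|P_v|. \tag{5.2}$$

If $m_v\ge3$, any two consecutive angles $\alpha,\alpha'$ of $P_v$ satisfy
$$\alpha+\alpha'\ge2\pi/3. \tag{5.3}$$
This is clear if one of them equals $\pi$, which covers the degenerate case. Otherwise the two sides at $\alpha$ span an isosceles triangle inside $P_v$, whose base angles are at most $\alpha'$. Hence $\alpha+2\alpha'\ge\pi$. Adding the symmetric inequality gives (5.3).

## 6. There is no arrangement with $k\ge6$

### 6.1. A lower bound for the total area

Let $v$ be a vertex of a face $F$, with neighbours $w,w'$ on the boundary of $F$. Define
$$\lambda(F,v)=\alpha(F,v)+\alpha(F,w)+\alpha(F,w')-\begin{cases}\pi&\text{if }p_F=3,\\0&\text{if }p_F\ge4,\end{cases}$$
and put $\Lambda_v=\sum_{F\ni v}\lambda(F,v)$. By (5.1), $\Lambda_v\ge0$.

For every face,
$$\sum_{v\in F}\lambda(F,v)\le3\Big(\sum_{v\in F}\alpha(F,v)+(p_F-4)\pi\Big).$$
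Sum this over all faces, using (5.2), $\sum m_v=f_1$ and $\sum p_F=2f_1$. The result is
$$\sum_v\Lambda_v\le3\Big(2\sum_v|P_v|-4\pi(f_0-f_1+f_2)\Big).$$
Therefore the *reduced areas* $R_v=|P_v|-\Lambda_v/6$ satisfy
$$\sum_vR_v\ge2\pi. \tag{6.1}$$

Let $\beta_v$ be the number of edges from $v$ to non-double vertices, plus the number of non-triangular faces at $v$. For an edge from $v$ to $w$, the two angles at $w$ adjacent to it both appear in $\Lambda_v$, and they are consecutive angles of $P_w$. So (5.2) and (5.3) give
$$\Lambda_v\ge2|P_v|-4\pi+\frac{2\pi}3\beta_v.$$
In particular,
$$R_v\le\tfrac23|P_v|\quad\text{if }\beta_v\ge6. \tag{6.2}$$

### 6.2. An upper bound at each vertex

Put $u=\tan^2(\varepsilon/2)$, so that $\varepsilon^2\le4u$ and $u\le\tan^2(\pi/12)=7-4\sqrt3$. Define
$$\begin{aligned}q(m)&=\tfrac7{12}\,m(m-2)-\tfrac{29}{100}(m-2)(m-3)-\tfrac{19}{300}(m-3)(m-5)\\&=0.23m^2+0.79m-2.69.\end{aligned}$$
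Its values at $m=3,4,5,6$ are $1.75,\ 4.15,\ 7.01,\ 10.33$.

**Lemma 6.1.** *If $m=m_v\ge3$, then $R_v\le q(m)\,u$.*

*Proof.* Recall that $R_v\le|P_v|$. We may assume that $P_v$ is non-degenerate.

*Case 1: $m\le5$.* Among convex spherical $m$-gons of given perimeter, the regular one has the largest area [FT]. The regular $m$-gon of side $\varepsilon$ has area $2\pi-m\phi$, where its exterior angle $\phi$ satisfies $\cos(\phi/2)=\cos(\pi/m)/\cos(\varepsilon/2)$. Equivalently,
$$\cos\phi=\cos\tfrac{2\pi}m+\big(1+\cos\tfrac{2\pi}m\big)u.$$
For $m=3,4,5$ the areas are therefore
$$3\Big(\frac\pi6-\arcsin\frac{1-u}2\Big)\le\sqrt3\,u,\qquad 4\arcsin u\le4.01\,u,$$
$$5\Big(\arcsin\big(\cos\tfrac{2\pi}5+(1+\cos\tfrac{2\pi}5)u\big)-\frac\pi{10}\Big)\le7.01\,u.$$
The first bound follows from the mean value theorem. The other two functions are convex in $u$ and vanish at $0$, so it suffices to check them at $u=7-4\sqrt3$. There their ratios to $u$ are $4.003\ldots$ and $7.008\ldots$.

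*Case 2: $m\ge6$ and $\beta_v\ge6$.* The perimeter of $P_v$ is $\ell=m\varepsilon\le\pi$. The spherical isoperimetric inequality gives
$$|P_v|\le2\pi-\sqrt{4\pi^2-\ell^2}\le\frac{\ell^2}{(2+\sqrt3)\pi}.$$
By (6.2),
$$R_v\le\frac{8m^2u}{3(2+\sqrt3)\pi}\le0.23\,m^2u\le q(m)\,u.$$

*Case 3: $m\ge6$ and $\beta_v\le5$.* Let $c\ge3$ be the number of angles of $P_v$ that are smaller than $\pi$. View $P_v$ as a $c$-gon, and call a side of this $c$-gon *short* if its length is $\varepsilon$.

There are $2c$ sectors at $v$ with $\alpha(F,v)<\pi$. By (5.1), the face in such a sector is either non-triangular, or a triangle with a non-double vertex $w\ne v$. In the first case assign the sector to its face. In the second case assign it to one such edge $vw$.

We have assigned $2c$ sectors to at most $\beta_v\le5$ objects. A face receives at most one sector, and an edge at most two. Hence $c\le5$, and at least $2c-5$ edges receive two sectors. The line containing such an edge labels a short side.

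If $c=5$, the ten sectors split into five adjacent pairs. One circuit around $v$ runs twice around the pentagon, and every second side in this double circuit is short. Since $5$ is odd, all the sides are short. Then $m=5$, a contradiction.

If $c=4$, at least three edges receive two sectors. They lie on at least two lines, so there are at least two short sides. If $c=3$, there is at least one short side.

Cutting along a suitable diagonal when $c=4$, we see that $P_v$ is a union of at most two triangles. Each has one short side and a second side of the $c$-gon, of length $y\varepsilon$ say, and the numbers $y$ sum to at most $m-2$. Moreover $y\varepsilon\le\pi/2$, since no side exceeds half the perimeter.

A spherical triangle with sides $\varepsilon$ and $y\varepsilon$ enclosing an angle $\gamma$ has area
$$2\arg(1+te^{\mathrm i\gamma})\le2\arcsin t,\qquad t=\tan(\varepsilon/2)\tan(y\varepsilon/2).$$
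Here $t\le\tan(\pi/12)$, so $\arcsin t\le1.013\,t$. Also $\tan x\le4x/\pi$ on $[0,\pi/4]$, so $t\le4yu/\pi$. Hence
$$|P_v|\le\frac{8\cdot1.013}{\pi}(m-2)\,u\le2.58\,(m-2)\,u\le q(m)\,u.$$
The last inequality holds at $m=6$, where it reads $10.32\le10.33$, and $q(m)-2.58(m-2)$ is increasing for $m\ge6$. ∎

### 6.3. Conclusion

Double points have $R_v\le0$. Combining (6.1) and Lemma 6.1 with (4.1), (4.2) and (4.3), we get
$$\begin{aligned}\frac{2\pi}u\le\sum_{m\ge3}q(m)\,t_m&\le\tfrac72k(k-1)-\tfrac{87}{100}(k-1)(k-2)-\tfrac{19}{200}(k-2)(k-5)\\&=2.535k^2-0.225k-2.69.\end{aligned}$$
On the other hand, $\cot^2x>x^{-2}-\frac23$ for $0<x<\pi/2$. So
$$\frac{2\pi}u=2\pi\cot^2\frac\pi{2k}>\frac8\pi k^2-\frac{4\pi}3>2.546k^2-4.19.$$
Together these give $0.011k^2+0.225k<1.5$, which is false for every $k\ge6$.

Hence $k\le5$, and Proposition 4.3 completes the proof of Theorem A. ∎

## References

[AG] P. Aceto, M. Golla, *Topological line arrangements with high multiplicities*, arXiv:2607.09398.

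[AKP] S. Alexander, V. Kapovitch, A. Petrunin, *Alexandrov Geometry: Foundations*, AMS, 2024.

[AMP] P. Aceto, D. McCoy, J. Park, *Smooth realizations of line configurations*, arXiv:2607.09439.

[BLSWZ] A. Björner, M. Las Vergnas, B. Sturmfels, N. White, G. Ziegler, *Oriented Matroids*, 2nd ed., Cambridge, 1999.

[dB] M. de Borbon, *Point-balanced arrangements in the real projective plane and the Hirzebruch property*, arXiv:2610.09826.

[dBP] M. de Borbon, D. Panov, *A Miyaoka–Yau inequality for hyperplane arrangements in $\mathbb{CP}^n$*, arXiv:2411.09573.

[DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[Dol] I. Dolgachev, *Weighted projective varieties*, in Lecture Notes in Math. 956, Springer, 1982.

[Du] A. Dumitrescu, *The Dirac–Goodman–Pollack conjecture*, arXiv:2204.06101.

[FS] R. Fintushel, R. Stern, *Pseudofree orbifolds*, Ann. of Math. 122 (1985).

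[FT] L. Fejes Tóth, *Regular Figures*, Pergamon, 1964.

[Gö] L. Göttsche, *Modular forms and Donaldson invariants for 4-manifolds with $b_+=1$*, J. Amer. Math. Soc. 9 (1996).

[Han] Z. Han, *A note on weak Dirac conjecture*, arXiv:1701.06266.

[Hi] F. Hirzebruch, *Algebraic surfaces with extreme Chern numbers*, Russian Math. Surveys 40 (1985).

[Ka] T. Kawasaki, *The index of elliptic operators over V-manifolds*, Nagoya Math. J. 84 (1981).

[KM] D. Kotschick, J. Morgan, *SO(3)-invariants for 4-manifolds with $b_2^+=1$, II*, J. Differential Geom. 39 (1994).

[Ko] D. Kotschick, *SO(3)-invariants for 4-manifolds with $b_2^+=1$*, Proc. London Math. Soc. 63 (1991).

[La] A. Langer, *Logarithmic orbifold Euler numbers of surfaces with applications*, Proc. London Math. Soc. 86 (2003).

[LPS] B. Lund, G. Purdy, J. Smith, *A pseudoline counterexample to the strong Dirac conjecture*, arXiv:1202.3110.

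[Pa] D. Panov, *Real line arrangements with the Hirzebruch property*, Geom. Topol. 22 (2018).

[Re] Yu. Reshetnyak, *Inextensible mappings in a space of curvature no greater than K*, Siberian Math. J. 9 (1968).

[RS] D. Ruberman, L. Starkston, *Topological realizations of line arrangements*, Int. Math. Res. Not. (2019).

[Sh] I. Shnurnikov, *A $t_k$ inequality for arrangements of pseudolines*, Discrete Comput. Geom. 55 (2016).

[Un] P. Ungar, *2N noncollinear points determine at least 2N directions*, J. Combin. Theory Ser. A 33 (1982).
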